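\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=22mm]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Ss}{\mathbb S^{d-1}}
\newcommand{\Pp}{\mathbb P}
\newcommand{\Ee}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\ind}{ind}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title[Minimal Martin boundaries for Schr\"odinger operators]{\bfseries Minimal Martin boundaries for Schr\"odinger operators with asymptotically homogeneous potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider the equation $\Delta u=Vu$ on $\R^d$, $d\ge2$, where $V$ is smooth, positive and behaves at infinity like $|x|^\alpha w(x/|x|)$ with $\alpha>-2$. No symmetry or product structure is assumed. For a class of profiles $w$ that contains an open dense set, we determine all positive solutions. The minimal ones are the limits of the Martin kernel along geodesic rays of the Agmon metric $V\,dx^2$, and two rays give the same solution exactly when their distance at time $t$ is $O(\sqrt t)$. For Morse profiles the minimal Martin boundary is a union of cells, one for each minimizing critical direction of $w$. The result covers generic positive elliptic polynomials, and shows that their minimal Martin boundary can be a finite set. The proof is probabilistic.
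\end{abstract}

\section{Introduction and main result}

It is a classical problem to describe all positive solutions of an elliptic equation on a noncompact space; see the monograph of Pinsky \cite{Pin} and the survey of Pinchover \cite{P07}. A positive solution $u$ is called \emph{minimal} if every positive solution below $u$ is a multiple of $u$. By the theory of Martin \cite{Ma}, each positive solution is an integral of minimal ones in a unique way. The task is therefore to find the set of normalized minimal solutions, that is, the minimal Martin boundary. For $\Delta u=u$ on $\R^d$ it consists of the functions $e^{\theta\cdot x}$ with $\theta\in\Ss$.

For the Schr\"odinger equation
\begin{equation}\label{eq}
\Delta u=Vu\quad\text{on }\R^d
\end{equation}
this problem was taken up systematically by Murata \cite{M86,M90}. The explicit answers known to us rely on a symmetry or on a separation of variables. They concern radial potentials \cite{M86}, periodic potentials \cite{Ag84}, planar Ornstein--Uhlenbeck operators \cite{COR}, and operators in product or skew product form, for which we refer to Murata \cite{M90,M05} and Murata and Tsuchida \cite{MT17,MT22}. These answers extend to small and semismall perturbations \cite{P89,M97}, which leave the Martin boundary unchanged. The theory of Ancona \cite{An} needs no symmetry, but it requires a hyperbolic geometry, which is absent here. This leaves the following question.

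\emph{What are the positive solutions of \eqref{eq} when the leading term of $V$ depends on the direction and the variables do not separate?}

As far as we know, the answer has been missing even for $V=1+x_1^4+x_2^4-x_1^2x_2^2$, and for bounded potentials that are homogeneous of degree zero at infinity. For the latter class, scattering theory has been developed by Herbst \cite{He} and by Hassell, Melrose and Vasy \cite{HMV1,HMV2}, who found that the critical points of the angular profile govern the generalized eigenfunctions. Those works deal with polynomially bounded solutions, whereas positive solutions grow exponentially. In this paper we answer the question for generic profiles, in every dimension and for every degree $\alpha>-2$.

\ \

Let $d\ge2$. We work under the following condition.

\noindent{\bf Assumption (H)}: {\it $V\in C^\infty(\R^d)$ is positive, and there are $\alpha>-2$, $\delta>0$ and a positive function $w\in C^\infty(\Ss)$ such that, with $V_0(x)=|x|^\alpha w(x/|x|)$, for every multi-index $\iota$,
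$$|\partial^\iota(V-V_0)(x)|\le C_\iota|x|^{\alpha-\delta-|\iota|},\quad |x|\ge1.$$}

Every positive polynomial whose top-degree part is positive on $\Ss$ satisfies (H). Let $G$ be the minimal Green function of $-\Delta+V$, and let $K(x,y)=G(x,y)/G(0,y)$ be the Martin kernel. Let $\rho$ and $\rho_0$ be the distances of the Agmon metrics $V\,dx^2$ and $V_0\,dx^2$. A \emph{ray} is a curve $\gamma:[0,\infty)\to\R^d$ with $\gamma(0)=0$ and $\rho(\gamma(s),\gamma(t))=|s-t|$. A \emph{$\rho_0$-ray} is defined in the same way with $\rho_0$. Set $\beta=1+\alpha/2$, and let
$$\sigma_\theta(t)=\big(\beta t/\sqrt{w(\theta)}\big)^{1/\beta}\theta,\quad \theta\in\Ss,\ t\ge0,$$
be the half-line in direction $\theta$, parametrized by $\rho_0$-length. We call $\theta$ \emph{minimizing} if $\sigma_\theta$ is a $\rho_0$-ray, and denote the set of minimizing directions by $M$. It is compact and contains the global minima of $w$. Each $\theta\in M$ is a critical point of $w$ at which $\Hess w\ge-\frac12\beta^2w$; see Section \ref{s3}. We say that $\theta\in M$ is \emph{regular} if
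\begin{itemize}
\item[(R1)] $\Hess w(\theta)>-\frac12\beta^2w(\theta)$ as quadratic forms;
\item[(R2)] $\sigma_\theta$ is the only $\rho_0$-ray $\sigma$ with $\liminf_{t\to\infty}t^{-1/2}\rho_0(\sigma(t),\sigma_\theta(t))=0$.
\end{itemize}
The profile $w$ is \emph{regular} if every $\theta\in M$ is regular. We write $f\asymp g$ if $f/g$ lies between two positive constants.

\begin{theorem}\label{thm1}
Assume {\bf (H)}, and let $w$ be regular.
\begin{itemize}
\item[(i)] For every ray $\gamma$, the limit $u_\gamma=\lim_{t\to\infty}K(\cdot,\gamma(t))$ exists locally uniformly and is a minimal solution of \eqref{eq}. Every minimal solution $u$ with $u(0)=1$ is of this form.
\item[(ii)] For two rays, $u_\gamma=u_{\gamma'}$ if and only if $\rho(\gamma(t),\gamma'(t))=O(\sqrt t)$ as $t\to\infty$. In that case the distance is $o(\sqrt t)$.
\item[(iii)] For every ray $\gamma$,
$$u_\gamma(\gamma(t))\,G(0,\gamma(t))\asymp t^{-(d-1)/2}\,V(\gamma(t))^{(d-2)/2},\quad t\ge1.$$
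\end{itemize}
\end{theorem}

For Morse profiles the classes of rays can be listed. Let $\ind\theta$ be the number of negative eigenvalues of $\Hess w(\theta)$.

\begin{theorem}\label{thm2}
In the setting of Theorem $\ref{thm1}$, suppose that each $\theta\in M$ is a nondegenerate critical point of $w$. Then every ray has a limit direction in the finite set $M$. For each $\theta\in M$, the solutions $u_\gamma$ belonging to rays with direction $\theta$ form the image of a continuous injection from $\R^{\ind\theta}$ into $C(\R^d)$. The minimal Martin boundary is the disjoint union of these cells.
\end{theorem}

The next statement shows that the hypotheses hold generically, and gives two ways to check them.

\begin{proposition}\label{gen}
Fix $\alpha>-2$.
\begin{itemize}
\item[(i)] Every global minimum of $w$ is a regular minimizing direction.
\item[(ii)] Let $\psi\in C^\infty(\Ss)$ satisfy $0\le\psi<w$, $\psi(\theta)=0$, $\Hess\psi(\theta)>0$, and $\psi>0$ outside $\{\pm\theta\}$. If $\theta$ is minimizing for $w-\psi$, then it is a regular minimizing direction for $w$.
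\item[(iii)] The regular Morse profiles contain an open dense subset of the positive functions in $C^\infty(\Ss)$. If $\alpha\ge2$ is an even integer, the same holds within the homogeneous polynomials of degree $\alpha$ that are positive on $\Ss$.
\end{itemize}
\end{proposition}

Some remarks on these results and on the method are in order.

\begin{itemize}
\item[(i)] We study the diffusion $X$ obtained by conditioning with a solution $u$. On each dyadic time interval, $(X,\nabla\log u(X))$ solves the geodesic equations up to an error of the size of Brownian fluctuations (Lemma \ref{block}). Condition (R1) makes the geodesic flow hyperbolic \emph{relative to the rate $\sqrt t$}, and (R2) rules out distant competitors. So the errors do not accumulate, and $X$ stays at distance of order $\sqrt t$ from one ray. Semiconvexity of $\log u$ then gives a Harnack inequality on exactly that scale (Lemma \ref{tube}).

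\item[(ii)] Several ingredients are known in other contexts. Lemma \ref{local} is a Bernstein-type estimate in the spirit of Li and Yau \cite{LY}, and Lemma \ref{green} uses the method of Agmon \cite{Ag82}. The stochastic Newton equation for conditioned diffusions appears in Zambrini \cite{Za}, and \eqref{hess} is a local form of an estimate of Evans \cite{Ev}. Lemma \ref{lyap} is a metric version of the Lyapunov function of McGehee \cite{Mc}. Condition (R1) is the non-spiraling condition of celestial mechanics \cite{BTV,MMS}.

\item[(iii)] We do not treat profiles that fail to be regular; by Proposition \ref{gen} they form a nowhere dense set. Nor do we describe the non-minimal Martin boundary points, which are not needed to represent positive solutions.
\end{itemize}

The following example shows that the minimal Martin boundary need not be a sphere, even for a polynomial potential.

\begin{example}\label{ex}
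\begin{itemize}
\item[(i)] Let $d=2$ and $V(x)=1+x_1^4+x_2^4+b\,x_1^2x_2^2$ with $b>-2$. If $b<-1/4$ or $b>50/7$, then \eqref{eq} has exactly four normalized minimal solutions. If $-1/4<b<50/7$ and $b\ne2$, then the minimal Martin boundary consists of four points and four one-dimensional cells.
\item[(ii)] Let $d\ge2$, $\langle x\rangle=(1+|x|^2)^{1/2}$ and $V(x)=\langle x\rangle^\alpha\exp(kx_1/\langle x\rangle)$ with $k>(2+\alpha)^2/8$. Then \eqref{eq} has only one positive solution, up to a constant factor.
\end{itemize}
\end{example}

Section \ref{s2} collects local estimates and introduces the conditioned diffusions. Section \ref{s3} is deterministic and proves a rigidity property of approximate rays. In Section \ref{s4} we apply it to the diffusions. The statements above are proved in Section \ref{s5}.

\section{Preliminaries}\label{s2}

Assumption (H) is in force from now on. Constants $c,C>0$ may change from line to line. A solution always means a positive solution of $\Delta u=Vu$, and geodesics have constant speed. Let $B(x,r)$ be the open $\rho$-ball, and put $m(x)=1+\rho(0,x)$. Then $m(x)\asymp\langle x\rangle^\beta$ and $V(x)\asymp\langle x\rangle^\alpha$.

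To \emph{rescale at scale $T$} means to replace a path $x(t)$ by $T^{-1/\beta}x(Ts)$, and $V$ by
$$V_T(x)=T^{-\alpha/\beta}V(T^{1/\beta}x).$$
This divides $\rho$-lengths by $T$. By (H), $V_T\to V_0$ in $C^\infty_{\rm loc}(\R^d\setminus\{0\})$ as $T\to\infty$. There is also $\kappa>0$ such that
\begin{equation}\label{rho0}
|\rho(x,y)-\rho_0(x,y)|\le CR^{1-\kappa}\quad\text{if } m(x),m(y)\le R.
\end{equation}
Indeed, the set $\{m\le\sqrt R\}$ has diameter $O(\sqrt R)$ in both metrics, and for large $R$ we have $V/V_0=1+O(R^{-\delta/(2\beta)})$ outside it.

\begin{lemma}\label{local}
Let $1\le\ell\le m(x)$, let $u$ be a solution in $B(x,\ell)$, and put $f=\log u$. Then at the point $x$,
$$\nabla^2f\ge-C\ell^{-1}V\,I,\qquad |\nabla f|^2\le(1+C\ell^{-1})V.$$
\end{lemma}
\begin{proof}
Put $r=c\ell V(x)^{-1/2}$, with $c$ so small that $4r\le1+|x|$ and the Euclidean ball of radius $2r$ about $x$ lies in $B(x,\ell)$. Let $h=1/(c\ell)$, $U(z)=V(x+rz)/V(x)$ and $F(z)=hf(x+rz)$. On $\{|z|<2\}$ the function $U$ is bounded in $C^2$, and
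\begin{equation}\label{HJ}
h\Delta F+|\nabla F|^2=U.
\end{equation}
The Harnack inequality and interior estimates for $e^{F/h}$, on balls of radius $ch/2$, give $|\nabla F|\le C$ on $\{|z|\le3/2\}$.

Let $e$ be a unit vector and $g=-\partial_e^2F$. Differentiating \eqref{HJ} twice, we get
$$h\Delta g+2\nabla F\cdot\nabla g=2|\nabla\partial_eF|^2-\partial_e^2U\ge2g^2-C.$$
Take a smooth cutoff $0\le\chi\le1$ supported in $\{|z|<3/2\}$ with $\chi(0)=1$. At a positive maximum of $\chi^2g$ we have $\chi\nabla g=-2g\nabla\chi$, and hence $\chi^2(2g^2-C)\le Cg$. Multiplying by $\chi^2$ shows that $\chi^2g\le C$. This is the first assertion. The second follows from $|\nabla f|^2=V-\Delta f$.
\end{proof}

In particular, if $R\ge4$ and $u$ is a solution in $B(0,R)$ with $u(0)=1$, then
\begin{equation}\label{lip}
|\nabla f|\le C\sqrt V\quad\text{and}\quad f(x)\le\rho(0,x)+C\log m(x)\quad\text{in }B(0,R/2).
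\end{equation}

\begin{lemma}\label{green}
If $R\ge2$, $m(x),m(y)\le R$ and $\rho(x,y)\ge1$, then
$$R^{-C}e^{-\rho(x,y)}\le G(x,y)\le R^Ce^{-\rho(x,y)}.$$
\end{lemma}
\begin{proof}
After a Euclidean dilation by $V(y)^{1/2}$, the potential lies between two positive constants on $B(y,2)$. So the Harnack inequality holds uniformly on such balls. Comparison with a Dirichlet Green function gives $G(z,y)\ge cV(y)^{d/2-1}\ge R^{-C}$ when $\rho(z,y)=1$. Now integrate the gradient bound of Lemma \ref{local} for $\log G(\cdot,y)$ along a minimizing geodesic from $x$ to $y$, with $\ell=\min\{m(z),\rho(z,y)\}$ at the point $z$. If $z_0$ is the point of the geodesic closest to $0$, then $\rho(z,z_0)\le2m(z)$. Hence the integral of $1/\ell$ is at most $C\log R$, and the lower bound follows.

For the upper bound let $B=B(y,1/4)$, $v=\int_BG(\cdot,z)\,dz$ and $\phi=(1-1/R)\rho(\cdot,y)$. The function $v$ is the increasing limit of the solutions $v_j$ of $(-\Delta+V)v_j=\mathbf 1_B$ with zero boundary values on large balls. Testing with $e^{2\phi}v_j$ gives
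$$R^{-1}\int Ve^{2\phi}v_j^2\le\int(V-|\nabla\phi|^2)e^{2\phi}v_j^2\le\int_Be^{2\phi}v_j .$$
By the Cauchy--Schwarz inequality, $\int Ve^{2\phi}v^2\le R^C$. Restrict this integral to $B(x,1/4)$ and use the Harnack inequality in both variables of $G$. Since $\phi(x)\ge\rho(x,y)-2$, the upper bound follows.
\end{proof}

We next introduce the diffusions. Let $R\in[4,\infty]$, let $u$ be a solution in $B(0,R)$ with $u(0)=1$, and put $f=\log u$. Denote by $\Pp^u$ the law of
$$dX_t=V^{-1}\nabla f(X_t)\,dt+V^{-1/2}(X_t)\,dW_t,\quad X_0=0,$$
stopped at the exit time $\zeta$ from $B(0,R/2)$. Here $W$ is a standard Brownian motion. By \eqref{lip}, the process $\langle X\rangle^\beta$ has bounded drift and bounded diffusion coefficient, so $X$ does not explode when $R=\infty$. With $A=\Delta f/V=1-|\nabla f|^2/V\le1$, It\^o's formula gives
\begin{equation}\label{ito}
f(X_t)=t-\frac12\int_0^tA(X_s)\,ds+N_t,\quad t\le\zeta,
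\end{equation}
where $N$ is a martingale with $d\langle N\rangle_t\le C\,dt$.

Let $Z$ be the diffusion with generator $(2V)^{-1}\Delta$ started at $0$. Up to a bounded stopping time $\tau\le\zeta$, the law $\Pp^u$ has the Feynman--Kac density $e^{-\tau/2}u(Z_\tau)$ with respect to the law of $Z$. This has three consequences for solutions $u$ on the whole space.
\begin{itemize}
\item[(P1)] The map $u\mapsto\Pp^u$ is affine.
\item[(P2)] If $u_j$ are solutions in $B(0,R_j)$, $R_j\to\infty$, and $u_j\to u$ locally uniformly, then the law of $X_s$ under $\Pp^{u_j}$ converges in total variation to its law under $\Pp^u$.
\item[(P3)] $\Ee^u\int_0^\infty\varphi(X_t)\,dt=2\int\varphi(x)u(x)G(0,x)V(x)\,dx$ for Borel functions $\varphi\ge0$.
\end{itemize}
We also use two standard results of Martin theory; see \cite{Do} and \cite[Chapter 7]{Pin}. The second is not affected by our choice of clock.
\begin{itemize}
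\item[(M1)] Each solution $u$ on $\R^d$ equals $\int v\,\nu_u(dv)$ for a unique finite measure $\nu_u$ on the set of minimal solutions with $v(0)=1$. Consequently $u\le u'$ implies $\nu_u\le\nu_{u'}$.
\item[(M2)] If $u$ is minimal and $u(0)=1$, then $K(\cdot,X_t)\to u$ as $t\to\infty$, $\Pp^u$-almost surely.
\end{itemize}

\section{Approximate rays of the Agmon metric}\label{s3}

We say that a path $x$ is \emph{$\eta$-radial at scale $T$} if there is $\theta\in M$ such that $\rho(x(t),\sigma_\theta(t))\le\eta T$ for all $t\in[T/2,2T]$. Put $S(x)=|x|^{-\beta}\rho_0(0,x)$. This function is homogeneous of degree zero. It satisfies $S\le\sqrt w/\beta$ on $\Ss$, with equality exactly on $M$.

\begin{lemma}\label{lyap}
\begin{itemize}
\item[(i)] $S$ is nondecreasing along every $\rho_0$-ray. It is constant only along the rays $\sigma_\theta$, $\theta\in M$.
\item[(ii)] Let $x$ be a continuous path. Suppose that for some $\kappa'>0$, all large $t$ and all $s\in[t/2,t]$,
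$$|\rho(0,x(t))-t|\le Ct^{1-\kappa'},\qquad\rho(x(s),x(t))\le t-s+Ct^{1-\kappa'}.$$
Then, for every $\eta>0$, $x$ is $\eta$-radial at all large scales. In particular this holds for every ray.
\end{itemize}
\end{lemma}
\begin{proof}
Let $\xi$ be a curve in $\R^d\setminus\{0\}$ that is $1$-Lipschitz for $\rho_0$, and let $L=\rho_0(0,\xi)$. Since $|\xi|'\le V_0(\xi)^{-1/2}$,
$$\frac{\beta|\xi|'}{|\xi|}\le\frac{\beta}{\sqrt w\,|\xi|^\beta}\le\frac1L .$$
Therefore, almost everywhere,
\begin{equation}\label{mono}
(\log S(\xi))'\ge(L'-1)/L.
\end{equation}
Equality forces radial motion with unit speed in a direction of $M$. Along a $\rho_0$-ray we have $L'=1$, and (i) follows.

For (ii), by \eqref{rho0} we may replace $\rho$ by $\rho_0$, after decreasing $\kappa'$. Apply \eqref{mono} to a minimizing $\rho_0$-geodesic from $x(s)$ to $x(t)$. Along it $\int(1-L')\le Ct^{1-\kappa'}$, and hence $L\ge t/4$. So
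$$\log S(x(t))\ge\log S(x(s))-Ct^{-\kappa'},\quad t/2\le s\le t.$$
These errors are summable over dyadic scales, and $\log S$ is bounded. Hence $S(x(t))$ converges. Any sequence of rescalings of $x$ at scales tending to infinity has a subsequence that converges locally uniformly on $(0,\infty)$. The limit is a $\rho_0$-ray along which $S$ is constant. By (i) it is $\sigma_\theta$ for some $\theta\in M$.
\end{proof}

If $\theta\in M$, then $\sigma_\theta$ is a geodesic, and so $\nabla w(\theta)=0$. Write $V_0=e^{2\phi}$. The curvature operator along $\sigma_\theta$, acting on $\theta^\perp$, is
$$-e^{-2\phi}\big(\partial_r^2\phi\,I+\nabla^2\phi|_{\theta^\perp}\big)=-\frac{\Hess w(\theta)}{2\beta^2w(\theta)\,t^2}.$$
Let $H_i$ be the eigenvalues of $\Hess w(\theta)$. In a suitable parallel orthonormal frame, the components of a Jacobi field are thus combinations of $t^{1/2\pm\mu_i}$, where
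\begin{equation}\label{mu}
\mu_i^2=\frac14+\frac{H_i}{2\beta^2w(\theta)}
\end{equation}
for the transverse components, and $\mu_i=1/2$ for the tangential one. (When $\mu_i=0$, the second solution is $t^{1/2}\log t$.) If some $\mu_i^2$ were negative, $\sigma_\theta$ would contain conjugate points. This proves that $\Hess w\ge-\frac12\beta^2w$ on $M$.

\emph{In the rest of this section and in Section $\ref{s4}$, $w$ is regular.} By (R1) and compactness there is $\mu_0>0$ such that $\mu_i\ge\mu_0$ for all $i$ and all $\theta\in M$. We fix constants $q,\lambda\in(0,1)$ and $\eps\in(0,1/8)$ with
$$q\cosh(\mu_0\log2)>1,\qquad q(\lambda+\lambda^{-1})=2,\qquad 2^{2\eps}\lambda<1.$$

\begin{lemma}\label{three}
There is $\eta_0>0$ such that the following holds for all large $T$. Let $\xi,\xi'$ be geodesics on $[T/2,2T]$ with speeds in $[1/2,2]$, both $3\eta_0$-radial at scale $T$ with the same $\theta\in M$. Then $Y(t)=t^{-1/2}\rho(\xi(t),\xi'(t))$ satisfies
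$$Y(T)\le\frac q2\big(Y(T/2)+Y(2T)\big),\qquad\sup_{[T/2,2T]}Y\le2\big(Y(T/2)+Y(2T)\big).$$
\end{lemma}
\begin{proof}
Suppose that one of the inequalities fails along a sequence with $\eta_0\to0$ and $T\to\infty$. After rescaling and passing to a subsequence, both geodesics converge in $C^1([1/2,2])$ to some $\sigma_\theta$ with $\theta\in M$. Their difference solves a linear differential equation with uniformly convergent coefficients. Divided by its $C^1$-norm, it therefore converges, along a subsequence, to a nonzero Jacobi field $J$ along $\sigma_\theta$.

The components of $y(t)=t^{-1/2}J(t)$ are combinations of $t^{\pm\mu_i}$. So $|y|^2$ is a convex function of $\log t$, and
$$y_i(1/2)+y_i(2)=2\cosh(\mu_i\log2)\,y_i(1).$$
It follows that $0<\sup|y|\le|y(1/2)|+|y(2)|$ and $|y(1)|<\frac q2(|y(1/2)|+|y(2)|)$. Since a constant multiple of the rescaled $Y$ converges uniformly to $|y|$, this is a contradiction.
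\end{proof}

We say that a continuous path $x$ is \emph{$\eta$-straight at scale $T$ with defect $e$} if $0\le e\le T^{2\eps}$ and there is a geodesic $\xi$ with speed in $[1-\eta,1+\eta]$ such that
$$\rho(x(t),\xi(t))\le e\sqrt T,\qquad|\rho(0,x(t))-t|\le\eta T,\qquad t\in[T/2,2T].$$
Given $T_0\in[1,2)$, we write $T_k=2^kT_0$ and $I_k=[T_{k-1},T_{k+1}]$. No constant below depends on $T_0$.

\begin{proposition}\label{rigid}
There are $\eta>0$ and $k_*$ with the following property. Let $k_*\le k_0<n$. Suppose that at each scale $T_k$, $k_0\le k<n$, the path $x$ is $\eta$-radial, and both $x$ and $x'$ are $\eta$-straight with defect $e_k$. Put $Y(t)=t^{-1/2}\rho(x(t),x'(t))$. If $Y(T_n)\le T_n^{2\eps}$, then
\begin{equation}\label{rig}
\sup_{I_k}Y\le C\Big(\lambda^{k-k_0}T_{k_0}^{1/2}+\lambda^{n-k}Y(T_n)+\sum_{i=k_0}^{n-1}\lambda^{|k-i|}e_i\Big),\quad k_0\le k<n.
\end{equation}
\end{proposition}
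\begin{proof}
Write $Y_k=Y(T_k)$. We take $\eta$ small and $k_*$ large, and argue in two steps.

{\bf Step 1.} Let $k_0-1\le j\le n$, and assume that $\rho(x(t),x'(t))\le\eta_0t$ on $[T_j,T_n]$. For $j<k<n$, Lemma \ref{three} applies to the geodesics that approximate $x$ and $x'$ on $I_k$. Hence
$$Y_k\le\frac q2(Y_{k-1}+Y_{k+1})+Ce_k,\qquad\sup_{I_k}Y\le2(Y_{k-1}+Y_{k+1})+Ce_k.$$
The sequences $\lambda^{\pm k}$ solve $y_k=\frac q2(y_{k-1}+y_{k+1})$, and $q\lambda<1$. The discrete maximum principle gives
\begin{equation}\label{dmp}
Y_k\le\lambda^{k-j}\eta_0T_j^{1/2}+\lambda^{n-k}Y_n+C\sum_{j<i<n}\lambda^{|k-i|}e_i,\quad j\le k\le n.
\end{equation}
In particular, \eqref{rig} follows if the assumption of this step holds with $j=k_0-1$.

{\bf Step 2.} Suppose that no choice of $\eta$ and $k_*$ guarantees this assumption. Then there is a sequence of counterexamples with $\eta\to0$ and $k_0\to\infty$. In each of them, let $t^*<T_n$ be the last time at which $\rho(x(t),x'(t))\ge\eta_0t$. Let $j$ be the least index with $T_j\ge t^*$. Then \eqref{dmp} holds for this $j$. Since $2^{2\eps}\lambda<1$, its last two terms are at most $CT_k^{2\eps}$.

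Rescale at scale $T_j$, and pass to a subsequence along which $t^*/T_j\to s^*\in[1/2,1]$ and $n-j\to i^*\le\infty$. Along a further subsequence, $x$ converges to some $\sigma_\theta$ with $\theta\in M$, and $x'$ converges to a curve $\sigma$, locally uniformly for times between $s^*$ and $2^{i^*}$. The curve $\sigma$ is $1$-Lipschitz for $\rho_0$ and satisfies $\rho_0(0,\sigma(s))=s$. Moreover $\sigma(s^*)\ne\sigma_\theta(s^*)$, and \eqref{dmp} gives
$$\rho_0(\sigma(2^i),\sigma_\theta(2^i))\le\eta_0\lambda^i2^{i/2}\quad\text{for all integers }0\le i\le i^*.$$
Extend $\sigma$ back to the origin by a minimizing geodesic. If $i^*<\infty$, then $\sigma(2^{i^*})=\sigma_\theta(2^{i^*})$ because $Y_n\le T_n^{2\eps}$, and we extend $\sigma$ forward by $\sigma_\theta$. In either case we obtain a $\rho_0$-ray different from $\sigma_\theta$ that contradicts (R2).
\end{proof}

From now on, $\eta$ and $k_*$ are those of Proposition \ref{rigid}.

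\begin{corollary}\label{shadow}
Let $k_0\ge k_*$. Suppose that $x$ is $\eta$-radial and $\eta$-straight with defect $e_k$ at every scale $T_k$, $k\ge k_0$, and that $\rho(0,x(t))/t\to1$. Then there is a ray $\gamma$ such that
$$\sup_{t\in I_k}t^{-1/2}\rho(x(t),\gamma(t))\le C\Big(\lambda^{k-k_0}T_{k_0}^{1/2}+\sum_{i\ge k_0}\lambda^{|k-i|}e_i\Big),\quad k\ge k_0.$$
\end{corollary}
\begin{proof}
Let $x'_n:[0,T_n]\to\R^d$ be a minimizing geodesic from $0$ to $x(T_n)$. Its speed tends to $1$. So for large $n$, Proposition \ref{rigid} applies to $x$ and $x'_n$ with $Y(T_n)=0$. A subsequence of $x'_n$ converges locally uniformly to a ray, and \eqref{rig} passes to the limit.
\end{proof}

\section{Conditioned diffusions along a ray}\label{s4}

We say that a solution $u$ on $\R^d$ with $u(0)=1$ \emph{follows} the ray $\gamma$ if
$$\lim_{r\to\infty}\limsup_{s\to\infty}\Pp^u\big(\rho(X_s,\gamma(s))>r\sqrt s\big)=0.$$
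In this section we show that every ray is followed by exactly one solution.

\subsection{The diffusion is an approximate ray}

\begin{lemma}\label{block}
There is $\Lambda\ge1$ such that the following holds for all large $T$. Let $u$ be a solution in $B(0,R)$ with $u(0)=1$ and $4\Lambda T\le R\le\infty$. Then there are a random variable $e(T)\ge0$ and an event $E(T)$ with
$$\Ee^u[e(T)^2]\le C,\qquad\Pp^u(E(T)^c)\le CT^{-2\eps},$$
such that on $E(T)$:
\begin{itemize}
\item[(i)] $\zeta>2T$, and $m(X_t)\le\Lambda T$ and $|N_t|\le T^{1/2+\eps}$ for $t\le2T$;
\item[(ii)] $\int_{T/2}^{2T}|A(X_t)|\,dt\le e(T)\le T^\eps$;
\item[(iii)] there is a geodesic $\xi$, with speed within $e(T)/\sqrt T$ of $1$, such that $\rho(X_t,\xi(t))\le e(T)\sqrt T$ on $[T/2,2T]$.
\end{itemize}
The constants do not depend on $u$ or $R$.
\end{lemma}
\begin{proof}
Let $E'$ be the event that the martingale parts of $f(X)$ and $\langle X\rangle^\beta$ stay bounded by $T^{1/2+\eps}$ up to time $2T$. By Doob's inequality its complement has probability at most $CT^{-2\eps}$. On $E'$, (i) holds with a suitable $\Lambda$. By \eqref{ito} we also have $f(X_t)\ge t/2-T^{1/2+\eps}$ on $E'$. So \eqref{lip} gives $m(X_t)\ge cT$ for $T/4\le t\le2T$.

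Now rescale at scale $T$. Put $h=1/T$, $U=V_T$, $F(x)=hf(T^{1/\beta}x)$ and $\tilde X_s=T^{-1/\beta}X_{Ts}$. Then \eqref{HJ} holds, and
$$d\tilde X=U^{-1}\nabla F\,ds+\sqrt h\,U^{-1/2}\,d\tilde W$$
for a Brownian motion $\tilde W$. Let $\mathcal A$ be the rescaled set $\{cT\le m\le\Lambda T\}$. It lies in a fixed compact subset of $\R^d\setminus\{0\}$. By Lemma \ref{local}, $|\nabla F|\le C$ and $\nabla^2F\ge-CI$ on $\mathcal A$. Let
$$\tau=\min\big\{2,\inf\{s\ge1/4:\tilde X_s\notin\mathcal A\}\big\},$$
so that $\tau=2$ on $E'$. The generator of $\tilde X$ is $\mathcal L=(2U)^{-1}(h\Delta+2\nabla F\cdot\nabla)$. Differentiating \eqref{HJ} gives
$$\mathcal L\nabla F=\frac{\nabla U}{2U},\qquad\mathcal L\Delta F=\frac{\Delta U-2|\nabla^2F|^2}{2U}.$$
Apply It\^o's formula to $(s-\frac14)^2\Delta F(\tilde X_s)$ on $[\frac14,\tau]$. Its terminal value is at least $-C$, and
$$2(s-\tfrac14)\Delta F\le\frac{(s-\frac14)^2|\nabla^2F|^2}{2U}+2dU.$$
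We obtain
\begin{equation}\label{hess}
\Ee^u\int_{1/4}^\tau(s-\tfrac14)^2|\nabla^2F(\tilde X_s)|^2\,ds\le C.
\end{equation}
Set $e_0=0$ if $\tau\le1/2$, and otherwise
$$e_0=\Big(\int_{1/2}^\tau|\nabla^2F|^2ds\Big)^{1/2}+\sup_{1/2\le s\le\tau}\Big|\int_{1/2}^sU^{-1/2}d\tilde W\Big|+\sup_{1/2\le s\le\tau}\Big|\int_{1/2}^sU^{-1/2}\nabla^2F\,d\tilde W\Big|.$$
By \eqref{hess} and Doob's inequality, $\Ee^u[e_0^2]\le C$. We put $e(T)=C_1e_0$ with a large constant $C_1$, and $E(T)=E'\cap\{e(T)\le T^\eps\}$. The bound on $\Pp^u(E(T)^c)$ follows from Chebyshev's inequality. Since $A=h\Delta F/U$ and $dt=T\,ds$, (ii) holds as well.

For (iii), let $P=\nabla F(\tilde X)$. Using $U=|P|^2+h\Delta F$, we find
$$dP=\frac{|P|^2\nabla U}{2U^2}\,ds+\frac{h\Delta F\,\nabla U}{2U^2}\,ds+\sqrt h\,U^{-1/2}\nabla^2F\,d\tilde W.$$
The geodesic equations of $U\,dx^2$ are $\dot x=p/U$ and $\dot p=|p|^2\nabla U/(2U^2)$. On $E(T)$, the pair $(\tilde X,P)$ satisfies their integrated form on $[1/2,2]$ up to an error $C\sqrt h\,e_0\le CT^{\eps-1/2}$. By Gronwall's inequality, the exact solution with the same data at $s=1/2$ stays within $C\sqrt h\,e_0$ of $(\tilde X,P)$. Its speed $|p|/\sqrt U$ is constant, while $|P|^2/U=1-h\Delta F/U$ is within $Che_0$ of $1$ at some time. Undoing the rescaling gives (iii).
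\end{proof}

\begin{corollary}\label{chain}
Let $k_0$ be large, $k_0\le n$ and $R\ge4\Lambda T_n$. The event $\Omega(k_0,n)=\bigcap_{k=k_0}^nE(T_k)$ has probability at least $1-C2^{-2\eps k_0}$. On this event, for $T_{k_0}\le t\le T_{n+1}$ and $t/2\le s\le t$,
\begin{equation}\label{dist}
\rho(X_s,X_t)\le t-s+Ct^{1/2+\eps},\qquad|\rho(0,X_t)-t|\le C(T_{k_0}+t^{1/2+\eps}).
\end{equation}
In particular there is $k_1$, depending only on $k_0$, such that on $\Omega(k_0,n)$ the path $X$ is $\eta$-straight with defect $e(T_k)$ at the scales $T_k$, $k_1\le k\le n$.
\end{corollary}
\begin{proof}
The first inequality follows from Lemma \ref{block}(iii). Summing it over dyadic intervals, and using $m(X_{T_{k_0}})\le\Lambda T_{k_0}$, gives the upper bound for $\rho(0,X_t)$. For the lower bound, combine \eqref{lip} and \eqref{ito} with
$$\int_0^tA(X_s)\,ds\le T_{k_0}+Ct^\eps,\qquad|N_t|\le t^{1/2+\eps}.\qedhere$$
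\end{proof}

\subsection{Existence}
For a ray $\gamma$, let $T(\gamma)$ be a number such that $\gamma$ is $\eta$-radial at all scales $T\ge T(\gamma)$. It exists by Lemma \ref{lyap}.

\begin{proposition}\label{exist}
Let $\gamma$ be a ray, $t_j\to\infty$ and $\rho(y_j,\gamma(t_j))=O(t_j^{1/2+\eps})$. Suppose that $K(\cdot,y_j)\to u$ locally uniformly. Then for every large $k_0$ there is $s_0$, depending only on $k_0$ and $T(\gamma)$, such that
\begin{equation}\label{tight}
\Pp^u\big(\rho(X_s,\gamma(s))>r\sqrt s\big)\le C2^{-2\eps k_0}+C/r,\quad s\ge s_0,\ r\ge2,
\end{equation}
where $C$ depends only on $V$. In particular $u$ follows $\gamma$.
\end{proposition}
\begin{proof}
Fix $k_0$ and let $j$ be large. Write $y=y_j$, $t=t_j$ and $R=\rho(0,y)=t+O(t^{1/2+\eps})$. Then $u_j=K(\cdot,y)$ is a solution in $B(0,R)$. Choose $T_0$ and $n$ so that $T_n=t$. Fix an integer $l$ with $2^l\ge8\Lambda$, and put $T=T_{n-l}$, so that $R\ge4\Lambda T$. We work under $\Pp^{u_j}$.

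{\bf Step 1: $X_T$ nearly lies on a shortest path to $y$.} Let
$$\mathcal E(z)=\rho(0,z)+\rho(z,y)-\rho(0,y).$$
Let $3\le\rho(0,z)\le R/4$, and let $\tau$ be the hitting time of the closure of $B(z,1)$. The process $e^{-s/2}G(Z_s,z)$ is a supermartingale up to time $\tau$. By the Feynman--Kac density and Lemma \ref{green},
$$\Pp^{u_j}(\tau<\zeta)\le\sup_{B(z,1)}u_j\cdot\frac{G(0,z)}{\inf_{\partial B(z,1)}G(\cdot,z)}\le R^Ce^{-\mathcal E(z)}.$$
The set of such points $z$ is covered by $R^C$ of these balls, and $\mathcal E$ is $2$-Lipschitz. Hence there is an event $\Omega'\subset\Omega(k_0,n-l)$ of probability at least $1-C2^{-2\eps k_0}-o(1)$ on which
$$\mathcal E(X_T)\le C\log t,\qquad\rho(0,X_T)=T+O(t^{1/2+\eps}).$$

{\bf Step 2: $X_T$ is close to $\gamma(T)$.} On $\Omega'$, let $x':[0,t]\to\R^d$ consist of a minimizing geodesic from $0$ to $X_T$ followed by one from $X_T$ to $y$, traversed with constant speed $v$. Then $v=1+O(t^{\eps-1/2})$ and
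$$vs-C\log t\le\rho(0,x'(s))\le vs,$$
with $\rho(0,x'(s))=vs$ before the corner.

Let $\varphi$ be the angle by which $x'$ turns at $X_T$. The rescaled metrics are uniformly smooth near the corner. So joining the two points at distance $ct$ on either side of it shortens $x'$ by at least $c'\varphi^2t$. Thus $\varphi^2t\le C\log t$. On each $I_k$ that contains the corner, $x'$ therefore stays within $C\varphi t\le C\sqrt{t\log t}$ of the continuation of its first piece. It follows that $x'$ is $\eta$-straight at all scales $T_k$ with $k_*\le k<n$. Its defect is $C\sqrt{\log t}$ at no more than three scales, all comparable to $t$, and zero at the others.

Proposition \ref{rigid}, applied to $\gamma$ and $x'$, gives $\rho(x'(T),\gamma(T))=O(t^{1/2+\eps})$. Also $\rho(x'(T),X_T)\le|vT-\rho(0,X_T)|=O(t^{1/2+\eps})$. Hence $Y(s)=s^{-1/2}\rho(X_s,\gamma(s))$ satisfies $Y(T)=O(T^\eps)$ on $\Omega'$.

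{\bf Step 3: smaller scales.} Choose $k_2\ge\max\{k_1,k_*\}$ with $2^{k_2}\ge T(\gamma)$. By Step 2 and Corollary \ref{chain}, Proposition \ref{rigid} applies to $\gamma$ and $X$ on the scales $k_2\le k<n-l$. For $s\in I_k$ it gives, on $\Omega'$,
$$Y(s)\le C\lambda^{k-k_2}T_{k_2}^{1/2}+\lambda^{n-l-k}O(T^\eps)+C\sum_{i=k_2}^{n-l-1}\lambda^{|k-i|}e(T_i).$$
The first term is at most $1/2$ when $s\ge s_0$, for a suitable $s_0$. For fixed $s$ the second tends to $0$ as $j\to\infty$, since $2^\eps\lambda<1$. The third has expectation at most $C$. Markov's inequality and (P2) now give \eqref{tight}.
\end{proof}

\subsection{Uniqueness}
Given a ray $\gamma$, put $r_t=(t/V(\gamma(t)))^{1/2}$, and let $D_t(L)$ be the Euclidean ball with centre $\gamma(t)$ and radius $Lr_t$. Since $r_t/|\gamma(t)|\asymp t^{-1/2}$, for large $t$ we have $V\asymp V(\gamma(t))$ on this ball, and
$$B(\gamma(t),L\sqrt t/2)\subset D_t(L)\subset B(\gamma(t),2L\sqrt t).$$

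\begin{lemma}\label{tube}
If $u$ follows $\gamma$, then for every large $L$ and all sufficiently large $t$,
$$u(x)G(0,x)\asymp\omega_t:=t^{-(d-1)/2}V(\gamma(t))^{(d-2)/2},\quad x\in D_t(2L),$$
with constants independent of $t$.
\end{lemma}
\begin{proof}
Let $L$ be so large that $\Pp^u(X_t\in D_t(L))\ge1/2$ for all large $t$. We first compare occupation times with $\sqrt t$.

During a time $c\sqrt t$, and until it leaves $D_t(2L)$, the process $X$ is moved by at most $Ccr_t$ by its drift. Its martingale part is $O(t^{-1/4}r_t)$ in $L^2$. So, for small $c$, the expected time spent in $D_t(2L)$ is at least $c\sqrt t/4$.

By \eqref{lip}, the values of $f$ on $D_t(10L)$ lie in an interval $J$ of length $CL\sqrt t$. Let $\Phi$ be a primitive of $\exp(-c\operatorname{dist}(\cdot,J))$. By \eqref{ito}, for small $c$ the drift of $\Phi(f(X))$ is at least $\Phi'(f(X))/4$. The oscillation of $\Phi$ is $|J|+2/c$. So the expected time spent in $D_t(10L)$ is at most $CL\sqrt t$.

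Note that $\omega_t=\sqrt t/(V(\gamma(t))r_t^d)$. By (P3), the average of $uG(0,\cdot)/\omega_t$ is therefore bounded below on $D_t(2L)$ and bounded above on $D_t(10L)$. Apply Lemma \ref{local} to $u$ and to $G(0,\cdot)$, with $\ell\asymp t$. It shows that
$$g(z)=\log\frac{u(\gamma(t)+r_tz)\,G(0,\gamma(t)+r_tz)}{\omega_t}+C|z|^2$$
is convex on $\{|z|\le10L\}$. A convex function is at most its average over a ball around the point. Hence Jensen's inequality gives $g\le C$ on $\{|z|\le8L\}$. There is also $z_0$ with $|z_0|\le2L$ and $g(z_0)\ge-C$. For $|z|\le2L$, convexity now gives $g(z)\ge2g(z_0)-g(2z_0-z)\ge-C$.
\end{proof}

\begin{proposition}\label{unique}
At most one solution follows a given ray, and such a solution is minimal.
\end{proposition}
\begin{proof}
Let $u$ and $v$ follow $\gamma$. By Lemma \ref{tube}, for large $L$ and $t$ we have $v\ge cu$ on $D_t(L)$, while $\Pp^u(X_t\in D_t(L))\ge1/2$. Under $\Pp^u$ the process $(v/u)(X_t)$ is a positive supermartingale. It thus has an almost sure limit $\Xi$, and $\Pp^u(\Xi\ge c)\ge1/2$. Write $\Ee^u_x$ for the same diffusion started at $x$, and set
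$$u_*(x)=u(x)\,\Ee_x^u[\min\{\Xi,1\}].$$
Since $\Xi$ is invariant under time shifts, $u_*$ solves \eqref{eq}. It is positive, $u_*\le u$, and $u_*\le v$ by Fatou's lemma. By (M1), $\nu_u$ and $\nu_v$ are not mutually singular.

If $u$ were not minimal, we could split $\nu_u$ into two nonzero, mutually singular parts. By (P1), the corresponding normalized solutions have laws bounded by $C\Pp^u$. So both follow $\gamma$, contrary to what was just shown. Hence $u$ and $v$ are minimal. As $\nu_u$ and $\nu_v$ are point masses that are not mutually singular, $u=v$.
\end{proof}

\section{Proofs}\label{s5}

\begin{proof}[Proof of Theorem $\ref{thm1}$]
Let $\gamma$ be a ray. By the Harnack inequality, every sequence $K(\cdot,y_j)$ with $y_j\to\infty$ has a locally uniformly convergent subsequence. Propositions \ref{exist} and \ref{unique} show that exactly one solution $u_\gamma$ follows $\gamma$, that it is minimal, and that
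\begin{equation}\label{conv}
K(\cdot,y_j)\to u_\gamma\quad\text{whenever } t_j\to\infty\text{ and }\rho(y_j,\gamma(t_j))=O(t_j^{1/2+\eps}).
\end{equation}
Conversely, let $u$ be minimal with $u(0)=1$, and take $T_k=2^k$. By Lemma \ref{block} and the Borel--Cantelli lemma, $\Pp^u$-almost surely $E(T_k)$ occurs for all large $k$. Fix a sample path with this property for which (M2) also holds. By Corollary \ref{chain} and Lemma \ref{lyap}, it is $\eta$-radial and $\eta$-straight with defect $T_k^\eps$ at all large scales $T_k$, and $\rho(0,X_t)/t\to1$. Corollary \ref{shadow} provides a ray $\gamma$ with $\rho(X_{T_k},\gamma(T_k))=O(T_k^{1/2+\eps})$. By (M2) and \eqref{conv}, $u=u_\gamma$. This proves (i).

If $u_\gamma=u_{\gamma'}$, then one solution follows both rays. For some $r$ and all large $t$, the point $X_t$ then lies within $r\sqrt t$ of both $\gamma(t)$ and $\gamma'(t)$ with positive probability. So $\rho(\gamma(t),\gamma'(t))=O(\sqrt t)$. Conversely, this bound implies that $u_\gamma$ follows $\gamma'$, and so $u_\gamma=u_{\gamma'}$. Applying Proposition \ref{rigid} to $\gamma$ and $\gamma'$ with zero defects, and letting $n\to\infty$, improves the bound to $o(\sqrt t)$. This proves (ii), and (iii) is contained in Lemma \ref{tube}.
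\end{proof}

\begin{proof}[Proof of Theorem $\ref{thm2}$]
The set $M$ is compact and discrete, hence finite. By Lemma \ref{lyap} and continuity, the rescalings of a ray converge to a single $\sigma_\theta$ with $\theta\in M$. The geodesic equation shows that they converge in $C^1_{\rm loc}((0,\infty))$. By Theorem \ref{thm1}(ii), different directions give different solutions. Fix $\theta\in M$.

{\bf Step 1: geodesics with direction $\theta$.} Write a nearly radial curve as $e^{s/\beta}\vartheta(s)$ with $\vartheta(s)\in\Ss$. Its length element is
$$e^s\big(w(\vartheta)+O(e^{-\delta s/\beta})\big)^{1/2}\big(\beta^{-2}+|\vartheta'|^2\big)^{1/2}\,ds,$$
and the error term may be differentiated. Use normal coordinates at $\theta$ and put $z=(\vartheta,\vartheta')$. The Euler--Lagrange equation takes the form
\begin{equation}\label{ode}
z'=\mathbf Az+\mathcal N(s,z),
\end{equation}
where $\mathcal N(s,0)\to0$ and $D_z\mathcal N(s,z)\to0$ as $(s,z)\to(\infty,0)$. The linear part is
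$$\vartheta''+\vartheta'=(2\beta^2w(\theta))^{-1}\Hess w(\theta)\,\vartheta.$$
Its eigenvalues are $-1/2\pm\mu_i$, with $\mu_i$ as in \eqref{mu}. By (R1) and nondegeneracy, none of them equals $-1/2$ or $0$. Let $\mathbb X^-$, $\mathbb X^0$, $\mathbb X^+$ be the spectral subspaces for the intervals $(-\infty,-1/2)$, $(-1/2,0)$, $(0,\infty)$. Then $\dim\mathbb X^0=\ind\theta$.

Every ray with direction $\theta$ gives a solution $z\to0$ of \eqref{ode}. Conversely, such a solution gives a unit speed geodesic $\xi$, defined for large $t$, whose rescalings converge to $\sigma_\theta$. Since $\theta\in M$, we have $\rho(0,\xi(t))/t\to1$. By Corollary \ref{shadow} with zero defects, $\xi$ is within $O(\sqrt t)$ of a ray.

Two such geodesics are within $O(\sqrt t)$ of each other if and only if $z-\tilde z=O(e^{-s/2})$. Indeed, $t\asymp e^s$. The latter bound makes the two arclengths up to level $s$, as well as the two points at that level, differ by $O(e^{s/2})$. In the other direction, the former bound gives $\vartheta-\tilde\vartheta=O(e^{-s/2})$, and the equation gives the same bound for the derivatives. It remains to list the solutions $z\to0$ modulo $O(e^{-s/2})$.

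{\bf Step 2: the parameter.} Cut off $\mathcal N$ outside a small neighbourhood of $z=0$, and restrict to $s\ge s_1$ with $s_1$ large. Then $\mathcal N$ is globally Lipschitz in $z$ with an arbitrarily small constant, and the tails of the solutions tending to $0$ are unchanged. Apply the contraction principle to the variation of constants formula (the Lyapunov--Perron method, see \cite{Co}), first with the weight $1$ and then with the weight $e^{s/2}$. This gives two facts.
\begin{itemize}
\item[(a)] For each $(a^-,a)\in\mathbb X^-\times\mathbb X^0$, exactly one bounded solution has these components at $s_1$. It depends continuously on $(a^-,a)$, and tends to $0$ locally uniformly in $(a^-,a)$.
\item[(b)] For each solution $z$ and each $a^-\in\mathbb X^-$, exactly one solution $\tilde z$ has $\mathbb X^-$-component $a^-$ at $s_1$ and satisfies $\tilde z-z=O(e^{-s/2})$.
\end{itemize}
Let $z_a$ be the solution in (a) with $a^-=0$. By (a) and (b), each class contains exactly one $z_a$. Let $\xi_a$ be the corresponding geodesic and $\gamma_a$ a ray within $O(\sqrt t)$ of it. By Theorem \ref{thm1}(ii), $a\mapsto u_{\gamma_a}$ is a bijection from $\mathbb X^0$ onto the set of solutions with direction $\theta$.

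{\bf Step 3: continuity.} Let $a_i\to a$. Start the arclength parameters at a common large level $s$, with a common value. Then $\xi_{a_i}(t)\to\xi_a(t)$, and the rescalings of $\xi_{a_i}$ converge to $\sigma_\theta$ uniformly in $i$. By Corollary \ref{shadow} we can choose $\gamma_{a_i}$ so that $\rho(\gamma_{a_i}(t),\xi_{a_i}(t))\le C\sqrt t$ for large $t$, uniformly in $i$. In particular, $T(\gamma_{a_i})$ can be taken independent of $i$. So \eqref{tight} holds for $u_{\gamma_{a_i}}$ and $\gamma_{a_i}$ uniformly in $i$. By (P2), every limit point of $u_{\gamma_{a_i}}$ follows $\gamma_a$, and hence equals $u_{\gamma_a}$.
\end{proof}

\begin{proof}[Proof of Proposition $\ref{gen}$]
(i) Let $\theta$ be a global minimum. Every path from $0$ to $\Ss$ has $\rho_0$-length at least $\sqrt{w(\theta)}/\beta$. So $\theta\in M$ and $S(\theta)=\min S$. Condition (R1) is clear. If $\sigma$ is as in (R2), then $S(\sigma(t))\to S(\theta)$ along a sequence $t\to\infty$. By Lemma \ref{lyap}(i), $S$ is constant along $\sigma$, and $\sigma$ is a half-line. Hence $\sigma=\sigma_\theta$.

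(ii) Passing from $w-\psi$ to $w$ does not decrease any length and preserves the length of $\sigma_\theta$. So $\theta\in M$. Moreover
$$\Hess w(\theta)>\Hess(w-\psi)(\theta)\ge-\tfrac12\beta^2w(\theta),$$
which is (R1). For small $c>0$, the function
$$x\mapsto\rho_0(\sigma_\theta(1-c),x)+\rho_0(x,\sigma_\theta(1+c))-2c$$
is smooth and nonnegative near $\sigma_\theta(1)$, and vanishes at that point. It dominates $\rho_0(0,x)+\rho_0(x,\sigma_\theta(2))-2$. By scaling,
$$\rho_0(0,x)+\rho_0(x,\sigma_\theta(2t))\le2t+Ct^{-1}\rho_0(x,\sigma_\theta(t))^2\quad\text{if }\rho_0(x,\sigma_\theta(t))\le c't.$$
Let $\sigma$ be as in (R2). Follow $\sigma$ up to time $t$, and then go to $\sigma_\theta(2t)$ along a minimizing geodesic. Along a sequence $t\to\infty$, this path has length $2t+o(1)$ for the profile $w$. For the profile $w-\psi$ its length is at least $2t$. Hence $\psi(\sigma/|\sigma|)$ vanishes identically. So $\sigma$ lies on the line $\R\theta$, and $\sigma=\sigma_\theta$.

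(iii) Put $\psi_\theta(\vartheta)=|\vartheta-\theta|^2$ in the smooth case, and $\psi_\theta(\vartheta)=1-(\vartheta\cdot\theta)^2$ in the polynomial case. Call a critical point $\theta$ \emph{good} if it is not minimizing, or if it is minimizing for $w-c\psi_\theta$ with some small $c>0$. By (ii), a Morse profile all of whose critical points are good is regular.

We claim that goodness of a nondegenerate critical point persists under small perturbations. For non-minimizing points this follows from the continuous dependence of $S$ on $w$. In the other case, let $\tilde w$ be close to $w$. Rotate it slightly and multiply it by a constant, so that $\theta$ is a critical point of $\tilde w$ and $\tilde w(\theta)=w(\theta)$. Then $\tilde w-w$ is small in $C^2$, and vanishes together with its gradient at the zeros of $\psi_\theta$. (In the polynomial case both profiles are even.) So $\tilde w-\frac c2\psi_\theta\ge w-c\psi_\theta$, with equality at $\theta$, and the claim follows. The Morse profiles with only good critical points thus form an open set.

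Morse profiles are dense. In the polynomial case this follows from Sard's theorem by adding a quadratic form, since $\vartheta\mapsto\vartheta\otimes\vartheta$ is an immersion. If $\theta$ is minimizing for $w$, then it is a good critical point of $w+c\psi_\theta$ for every $c>0$, and this perturbation stays in the class considered. Treating the finitely many critical points one after another, with successively smaller $c$, proves density.
\end{proof}

\begin{proof}[Proof of Example $\ref{ex}$]
(i) Here $\beta=3$ and $w=1+(b-2)\cos^2\varphi\sin^2\varphi$ in the polar angle $\varphi$. Let $b<2$. The four diagonal directions are nondegenerate global minima, so they are regular and minimizing. The only other critical points are the four axis directions, where $w=1$ and $w''=2(b-2)$.

If $b<-1/4$, then $w''<-9/2=-\beta^2w/2$ there, and the axis directions are not minimizing. If $-1/4<b<2$, take $\phi=x_1^3/3-x_1x_2^2/4$. Then
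$$V_0-|\nabla\phi|^2=\Big(b+\frac14\Big)x_1^2x_2^2+\frac{15}{16}x_2^4\ge c\,x_2^2|x|^2.$$
So, for the profile $w-c\sin^2\varphi$ with $c$ small, every path from $0$ to $(r,0)$ has length at least $\phi(r,0)=r^3/3$. This is the length of the segment. By Proposition \ref{gen}(ii) and symmetry, the axis directions are regular and minimizing, and they have index one. In both cases Theorem \ref{thm2} gives the assertion.

For $b>2$, a rotation by $\pi/4$ turns $V_0$ into a positive multiple of the same polynomial with parameter $b'=(12-2b)/(2+b)\in(-2,2)$. We have $b'<-1/4$ exactly when $b>50/7$, and $b'>-1/4$ exactly when $b<50/7$.

(ii) The profile $w(\theta)=e^{k\theta_1}$ has the two critical points $\pm e_1$. At $e_1$ we have $\Hess w=-kwI$ with $k>\beta^2/2$, so $e_1\notin M$. The point $-e_1$ is a nondegenerate global minimum. By Proposition \ref{gen}(i) and Theorem \ref{thm2} there is exactly one normalized minimal solution, and (M1) finishes the proof.
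\end{proof}

\begin{thebibliography}{99}

\bibitem{Ag82} S. Agmon: \emph{Lectures on Exponential Decay of Solutions of Second-Order Elliptic Equations}, Princeton Univ. Press, 1982.

\bibitem{Ag84} S. Agmon: On positive solutions of elliptic equations with periodic coefficients in $\R^n$, spectral results and extensions to elliptic operators on Riemannian manifolds, in: \emph{Differential Equations (Birmingham, 1983)}, North-Holland, 1984, 7--17.

\bibitem{An} A. Ancona: Negatively curved manifolds, elliptic operators, and the Martin boundary, \emph{Ann. of Math.} {\bf 125} (1987), 495--536.

\bibitem{BTV} V. Barutello, S. Terracini and G. Verzini: Entire parabolic trajectories as minimal phase transitions, \emph{Calc. Var. Partial Differential Equations} {\bf 49} (2014), 391--429.

\bibitem{Co} W. A. Coppel: \emph{Stability and Asymptotic Behavior of Differential Equations}, Heath, 1965.

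\bibitem{COR} M. Cranston, S. Orey and U. R\"osler: The Martin boundary of two dimensional Ornstein--Uhlenbeck processes, in: \emph{Probability, Statistics and Analysis}, Cambridge Univ. Press, 1983, 63--78.

\bibitem{Do} J. L. Doob: Conditional Brownian motion and the boundary limits of harmonic functions, \emph{Bull. Soc. Math. France} {\bf 85} (1957), 431--458.

\bibitem{Ev} L. C. Evans: Adjoint and compensated compactness methods for Hamilton--Jacobi PDE, \emph{Arch. Ration. Mech. Anal.} {\bf 197} (2010), 1053--1088.

\bibitem{HMV1} A. Hassell, R. Melrose and A. Vasy: Spectral and scattering theory for symbolic potentials of order zero, \emph{Adv. Math.} {\bf 181} (2004), 1--87.

\bibitem{HMV2} A. Hassell, R. Melrose and A. Vasy: Microlocal propagation near radial points and scattering for symbolic potentials of order zero, \emph{Anal. PDE} {\bf 1} (2008), 127--196.

\bibitem{He} I. Herbst: Spectral and scattering theory for Schr\"odinger operators with potentials independent of $|x|$, \emph{Amer. J. Math.} {\bf 113} (1991), 509--565.

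\bibitem{LY} P. Li and S.-T. Yau: On the parabolic kernel of the Schr\"odinger operator, \emph{Acta Math.} {\bf 156} (1986), 153--201.

\bibitem{Ma} R. S. Martin: Minimal positive harmonic functions, \emph{Trans. Amer. Math. Soc.} {\bf 49} (1941), 137--172.

\bibitem{Mc} R. McGehee: Triple collision in the collinear three-body problem, \emph{Invent. Math.} {\bf 27} (1974), 191--227.

\bibitem{MMS} R. Moeckel, R. Montgomery and H. S\'anchez Morgado: Free time minimizers for the three-body problem, \emph{Celestial Mech. Dynam. Astronom.} {\bf 130} (2018).

\bibitem{M86} M. Murata: Structure of positive solutions to $(-\Delta+V)u=0$ in $\R^n$, \emph{Duke Math. J.} {\bf 53} (1986), 869--943.

\bibitem{M90} M. Murata: On construction of Martin boundaries for second order elliptic equations, \emph{Publ. Res. Inst. Math. Sci.} {\bf 26} (1990), 585--627.

\bibitem{M97} M. Murata: Semismall perturbations in the Martin theory for elliptic equations, \emph{Israel J. Math.} {\bf 102} (1997), 29--60.

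\bibitem{M05} M. Murata: Uniqueness theorems for parabolic equations and Martin boundaries for elliptic equations in skew product form, \emph{J. Math. Soc. Japan} {\bf 57} (2005), no. 2.

\bibitem{MT17} M. Murata and T. Tsuchida: Positive solutions of Schr\"odinger equations and Martin boundaries for skew product elliptic operators, \emph{Adv. Differential Equations} {\bf 22} (2017), 621--692.

\bibitem{MT22} M. Murata and T. Tsuchida: Positive solutions of Schr\"odinger equations in product form and Martin compactifications of the plane, \emph{Ann. Sc. Norm. Super. Pisa Cl. Sci.} {\bf 23} (2022), no. 3.

\bibitem{P89} Y. Pinchover: Criticality and ground states for second-order elliptic equations, \emph{J. Differential Equations} {\bf 80} (1989), 237--250.

\bibitem{P07} Y. Pinchover: Topics in the theory of positive solutions of second-order elliptic and parabolic partial differential equations, arXiv:math/0512430.

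\bibitem{Pin} R. G. Pinsky: \emph{Positive Harmonic Functions and Diffusion}, Cambridge Univ. Press, 1995.

\bibitem{Za} J.-C. Zambrini: Variational processes and stochastic versions of mechanics, \emph{J. Math. Phys.} {\bf 27} (1986), 2307--2330.

\end{thebibliography}

\end{document}
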